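\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\tq}{\tilde q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Roth's and Schmidt's theorems for $q$-series]{Roth's and Schmidt's Theorems for Series of Rogers--Ramanujan Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove analogues of Roth's theorem and of Schmidt's subspace theorem for convergent $q$-hypergeometric multisums, regarded as Laurent series in $q$. This class contains both sides of the Rogers--Ramanujan, Capparelli and Kanade--Russell identities, as well as Nahm sums, mock theta functions and Eisenstein series. It follows that a linear relation with polynomial coefficients among given series of this kind is true once it holds for $1+\varepsilon$ times as many coefficients as it has unknowns, plus a constant. The $\varepsilon$ cannot be removed. No modularity is assumed. The proof takes place at the unit circle, where we show that every multisum obeys a transformation law of finite rank.
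\end{abstract}

\maketitle

\section{Introduction and background}\label{Sec_intro}

Let $\N=\Z_{\geq0}$. For $n\in\N\cup\{\infty\}$ we write
\[(a)_n:=(a;q)_n=\prod_{0\le i<n}(1-aq^i).\]
The \emph{order} $\ord F$ of a Laurent series in $q$ is its least exponent, and the \emph{degree} $\deg F$ of a Laurent series in $1/q$ is its greatest exponent. We put $\e(z):=e^{2\pi iz}$. If $q=\e(\tau)$ with $\tau$ in the upper half-plane $\HH$, then $q^\beta$ means $\e(\beta\tau)$.

In the form given by Kanade and Russell and by Kur\c{s}ung\"oz, Capparelli's first partition theorem reads
\begin{equation}\label{Cap}
\sum_{m,n\geq 0}\frac{q^{2m^2+6mn+6n^2}}{(q;q)_m(q^3;q^3)_n}=(-q^2;q^6)_\infty(-q^4;q^6)_\infty(-q^3;q^3)_\infty .
\end{equation}
Berkovich and Uncu \cite{BU} proved \eqref{Cap} by approximating both sides with polynomials that satisfy a common recurrence. They then applied $q\mapsto1/q$ to these polynomials and obtained dual identities. Many related conjectures have since been settled, including the modulo $9$ identities of Kanade and Russell \cite{Mizuno,Xia}. Bartholdi \cite{Bartholdi} has developed a general search for proofs, which need not terminate.

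Identities of this kind, and the contiguous relations that accompany them, are usually discovered by experiment. One takes series $F_1,\dots,F_s$ and solves linear equations for polynomials $P_j$ that make
\begin{equation}\label{Form}
P_1(q)F_1(q)+\dots+P_s(q)F_s(q)
\end{equation}
vanish to high order. How far can such a relation hold without being true?

Counting unknowns shows that order $\deg P_1+\dots+\deg P_s$ can be reached for trivial reasons. The oldest polynomial versions in the subject nearly attain this order. Put $r_m:=(-1)^mq^{\binom m2}\sum_{n\ge0}q^{n^2+mn}/(q)_n$, so that $r_0$ and $-r_1$ are the Rogers--Ramanujan series. Since $r_{m+2}=r_{m+1}+q^mr_m$, we have $r_m=P_1r_0+P_2r_1$, where $P_1$ and $P_2$ are Schur's polynomials. Their degrees are at most $m^2/4$, and $\ord r_m=\binom m2$.

The assertion that one can never do much better than the count of unknowns is the power series analogue of the theorems of Roth \cite{Roth} and Schmidt \cite{Schmidt}. Kolchin \cite{Kolchin} asked in 1959 for a theorem of Roth's type for solutions of algebraic differential equations. The linear case was settled in \cite{CC,Osgood}; see also \cite[\S3.2]{CDT}.

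\begin{theorem}[Chudnovsky, Chudnovsky 1983; Osgood 1985]\label{THM_CO}
Let $F_1,\dots,F_s\in\C[[q]]$ be linearly independent over $\C(q)$ and satisfy linear differential equations over $\C(q)$. For every $\varepsilon>0$ there is a constant $C$ such that every non-zero form \eqref{Form} with $\deg P_j\le D$ has order at most $(s+\varepsilon)D+C$.
\end{theorem}

This theorem does not reach the series of partition theory. By the P\'olya--Carlson theorem, an irrational series with integer coefficients that converges in the unit disc has the unit circle as a natural boundary, so it satisfies no such equation. Modular forms satisfy non-linear differential equations. For them, Nesterenko's multiplicity estimate \cite{Nesterenko} gives a bound that is linear in $D$, with a large constant. For a general multisum no differential equation in $q$ is available.

Our aim is to prove the sharp bound for all of these series. By a \emph{multisum} we mean a series
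\begin{equation}\label{Multisum}
\sum_{n\in\Delta}(-1)^{\sigma(n)}q^{Q(n)}\prod_{i=1}^{I}\bigl(\pm q^{a_i+b_i\ell_i(n)};q^{b_i}\bigr)_\infty^{\pm1}.
\end{equation}
Here $\Delta$ is the set of lattice points of a rational polyhedron in $\R^d$, $d\geq 0$, and $a_i,b_i$ are positive integers. The functions $\sigma,\ell_i$ are affine with integer coefficients, and $\ell_i\geq0$ on $\Delta$. Finally, $Q$ is an integer-valued polynomial of degree at most $2$, and $\{n\in\Delta:Q(n)\le N\}$ is finite for every $N$.

Let $\cR\subset\Z((q))$ be the set of integer linear combinations of multisums. It is a ring containing $\Z[q^{\pm1}]$. Since $(a)_n=(a)_\infty/(aq^n)_\infty$, finite products and $q$-binomial coefficients may occur in the summands. Thus $\cR$ contains the products $(\pm q^a;q^b)_\infty^{\pm1}$, the series of Andrews--Gordon type, Nahm sums with integer exponents, Ramanujan's mock theta functions, and false and indefinite theta series. It also contains the Eisenstein series $E_2,E_4,E_6$, since a factor $n^k$ counts the lattice points of a cube.

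\begin{theorem}\label{THM_Main}
Let $F_1,\dots,F_s\in\cR$ and $\varepsilon>0$. There is a constant $C$ with the following property. If $D_j\in\N$ and $P_j\in\C[q]$ has degree at most $D_j$, then either $\sum_jP_jF_j=0$ or
\[\ord\sum_{j=1}^sP_jF_j\leq(1+\varepsilon)(D_1+\dots+D_s)+C.\]
\end{theorem}

The statement is false for $\varepsilon=0$, because $\sum_{n\geq0}q^{n^2}$ agrees with a polynomial of degree $N^2$ up to order $(N+1)^2$. As far as we know, Theorem~\ref{THM_Main} is new even for $F_1=1$, $F_2=(q)_\infty$. We deduce it from a subspace theorem in which $q$ and $1/q$ play symmetric roles.

\begin{theorem}\label{THM_Subspace}
Let $L_1,\dots,L_s$ be linear forms in $s$ variables with coefficients in $\cR$. Let $M_1,\dots,M_s$ be linear forms with coefficients in $\{F(1/q):F\in\cR\}$. Assume that both systems have non-zero determinant. For every $\varepsilon>0$ there are a constant $C$ and finitely many proper subspaces of $\Q(q)^s$ such that every $x\in\Q[q]^s$ outside these subspaces satisfies
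\begin{equation}\label{Subspace_ineq}
\sum_{j=1}^s\ord L_j(x)-\sum_{j=1}^s\deg M_j(x)\leq\varepsilon\deg x+C.
\end{equation}
Here $\deg x$ is the greatest degree of an entry of $x$.
\end{theorem}

The following property replaces the differential equation. We say that $F$ has \emph{finite rank} if there are finitely many holomorphic functions $g_1,\dots,g_r$ on $\HH$, with a common period $p\in\Z_{>0}$, such that near every positive integer $\tau_0$
\begin{equation}\label{Finite_rank}
F\bigl(\e(-1/\tau)\bigr)=\sum_{j=1}^rZ_j(\tau)g_j(\tau)\qquad(\tau\in\HH),
\end{equation}
where the $Z_j$ are meromorphic in a full neighborhood of $\tau_0$. The $Z_j$ may depend on $\tau_0$, but the $g_j$ may not.

\begin{theorem}\label{THM_Rank}
Every $F\in\cR$ converges for $0<|q|<1$ and has finite rank.
\end{theorem}

This is a weak form of Zagier's holomorphic quantum modularity. Formulas of this shape arise from the factorization of state integrals, studied by Garoufalidis and Kashaev \cite{GK} and by Garoufalidis and Zagier \cite{GZ}. Garoufalidis and Wheeler \cite{GW} proved a stronger property for ${}_r\phi_{r-1}$ and for several other examples, and they expect it for all proper $q$-hypergeometric modules; see also \cite{GRW}. We use the same kind of integrals. The additional work consists in treating many variables, and sums whose integral diverges.

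In Section~\ref{Sec_Integral} we bring multisums to a normal form and derive a bilinear formula for them. Theorem~\ref{THM_Rank} is proved in Section~\ref{Sec_Rank}. Section~\ref{Sec_Size} contains estimates for the forms \eqref{Form} inside the unit disc. The main step is in Section~\ref{Sec_Aux}, where an auxiliary form compares one approximation with many of its modular translates. Theorems~\ref{THM_Main} and~\ref{THM_Subspace} and their implications follow in Section~\ref{Sec_Proof}. Section~\ref{Sec_Outlook} records what remains open.

\section{A normal form and a bilinear formula}\label{Sec_Integral}

Let $A$ be a symmetric $d\times d$ matrix with entries in $\N$ and positive diagonal. Let $\ell_{d+1},\dots,\ell_m$ be linear forms in $d$ variables with coefficients in $\N$. For $x\in\C^m$ put
\begin{equation}\label{Phi}
\Phi(x;q):=\sum_{n\in\N^d}q^{nAn/2}\prod_{j\le d}\frac{x_j^{n_j}}{(q)_{n_j}}\prod_{j>d}\frac1{(x_jq^{\ell_j(n)})_\infty}.
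\end{equation}
The function $\Phi(x;\e(\tau))\prod_{j>d}(x_j)_\infty$ is holomorphic on $\C^m\times\HH$.

\begin{lemma}\label{Lemma_Normal}
Every multisum is a $\Z[q^{\pm1}]$-linear combination of series \eqref{Phi} with $x_j=\zeta_jq^{\beta_j}$, where the $\zeta_j$ are roots of unity, $\beta_j\in\Q$, and $\beta_j>0$ for $j>d$.
\end{lemma}

\begin{proof}
The lattice points in a Boolean combination of rational polyhedra form a finite disjoint union of sets $v+\N v_1+\dots+\N v_k$ with linearly independent integer vectors $v_i$ \cite{ES}. So we may assume that $\Delta=\N^d$. The bilinear form $B$ attached to $Q$ then satisfies $B(v,v)\geq0$ on the orthant.

We claim that every rational cone in the orthant is a finite union of rational cones on each of which $B(u,v)\geq0$ for all $u,v$. If $B(v,v)>0$ for all $v\neq0$ in the cone, a fine enough subdivision will do. Otherwise, a vector $v\ne0$ with $B(v,v)=0$ minimizes the quadratic form. Hence $B(v,\cdot)$ is non-negative on the cone, and it vanishes on the face whose relative interior contains $v$. The last condition is rational and linear in $v$, so $v$ can be chosen rational. The cone is the union of the cones spanned by $v$ and a facet, and the claim follows by induction on the dimension.

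Decomposing once more, we may assume that $\Delta=\N^d$, and that $B$ and the $\ell_i$ have non-negative coefficients. We pass to the base $q$ by means of $(y^b;q^b)_\infty=\prod_{\zeta^b=1}(\zeta y)_\infty$, and we insert the factors $1=(q)_\infty/\bigl((q)_{n_j}(q^{n_j+1})_\infty\bigr)$. Then we expand every infinite product by Euler's formulas
\[\frac1{(y)_\infty}=\sum_{k\ge0}\frac{y^k}{(q)_k},\qquad (y)_\infty=\sum_{k\ge0}\frac{(-y)^kq^{\binom k2}}{(q)_k}.\]
Up to a monomial, the result is an absolutely convergent series $\sum_nq^{nAn/2}\prod_jx_j^{n_j}/(q)_{n_j}$ in more variables. Here $A$ has entries in $\N$, $x_j=\zeta_jq^{\beta_j}$, and $\beta_j>0$ whenever $A_{jj}=0$.

Suppose that $A_{ii}=A_{jj}=0$ and $A_{ij}>0$. The $q$-binomial theorem gives the unlinking identity of \cite{EKL},
\[\frac{q^{n_in_j}}{(q)_{n_i}(q)_{n_j}}=\sum_{k\geq0}\frac{(-1)^kq^{\binom k2}}{(q)_k(q)_{n_i-k}(q)_{n_j-k}}.\]
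We insert it and shift $n_i$ and $n_j$ by $k$. This lowers $A_{ij}$ by one and adds a variable with positive diagonal entry, while all entries stay non-negative. After finitely many steps, the variables with zero diagonal entry are not linked to each other. Summing over them gives \eqref{Phi}.
\end{proof}

In particular, every multisum converges for $0<|q|<1$.

Let $\hat A$ be the symmetric $m\times m$ matrix $\bigl(\begin{smallmatrix}A&\ell^T\\ \ell&0\end{smallmatrix}\bigr)$, and let $e_j$ be the unit vectors. On functions of $k\in\Z^m$ define $(S^vf)(k):=f(k+v)$ and
\[\cD_j:=1-S^{e_j}-x_jq^{k_j+\hat A_{jj}/2}S^{\hat Ae_j}\qquad(1\le j\le m).\]
These operators commute, because $\hat A$ is symmetric. Comparing terms in \eqref{Phi} shows that
\begin{equation}\label{f_rec}
\cD_jf=0\quad\text{for}\quad f(k):=\Phi(q^{k_1}x_1,\dots,q^{k_m}x_m;q).
\end{equation}

We now construct a solution of the transposed equations. Put $q=\e(\tau)$ and $\tq=\e(-1/\tau)$. Faddeev's quantum dilogarithm, in the normalization
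\[\varphi(u):=\frac{(\tq^{\,u+1};\tq)_\infty}{(\e(-u);q)_\infty},\]
extends meromorphically in $(u,\tau)$ to $\Re\tau>0$. Indeed, for $-1-\Re\tau<\Re u<0$,
\[\log\varphi(u)=-\int_{\R+i0}\frac{e^{-uw}}{(1-e^w)(1-e^{\tau w})}\frac{dw}w .\]
We use the following standard properties \cite[Appendix A]{AK}. The poles of $\varphi$ lie in $\N+\N\tau$, and its zeros lie in $-1-\tau-\N-\N\tau$. We have
\begin{equation}\label{phi_eq}
\varphi(u-\tau)=(1-\e(-u))\varphi(u),\qquad \varphi(u)\varphi(-1-\tau-u)=c(\tau)\,e^{\pi i(u+\frac{1+\tau}2)^2/\tau},
\end{equation}
with $c(\tau)$ holomorphic and non-zero. Finally, $\varphi(u)\to1$ as $u\to\infty$ in any closed sector on which $\Im u<0$ and $\Im(u/\tau)<0$, locally uniformly in $\tau$.

Call $\lambda\in\C$ a \emph{direction} if
\[\Im\lambda\leq0,\qquad\Im(\lambda/\tau)<0,\qquad\kappa:=-\pi\Im(\lambda^2/\tau)>0.\]
The directions form a sector, which contains $\lambda=1$ when $\tau\in\HH$. Write $\xi_-:=\max(-\xi,0)$, coordinatewise for vectors. As long as $v+\lambda\xi$ keeps a fixed distance from the poles of $\varphi^{\pm1}$, we have
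\begin{equation}\label{phi_bound}
|\varphi(v+\lambda\xi)|^{\pm1}\leq C'\exp\bigl(\pm\kappa\xi_-^2+C|\xi|\bigr)\qquad(\xi\in\R),
\end{equation}
where $C=2\pi|\lambda|\,|v+\frac{1+\tau}2|/|\tau|$ and $C'$ is locally uniform in $(\tau,\lambda,v)$. Indeed, $\varphi^{\pm1}$ stays bounded as $\xi\to+\infty$. This follows from the limit above or, near $\Im\lambda=0$, from the product. The second formula in \eqref{phi_eq} then deals with $\xi\to-\infty$.

For the rest of this section we assume that
\begin{equation}\label{Positive}
\xi A\xi-|\xi_-|^2+\sum_{j>d}\ell_j(\xi)_-^2>0\qquad\text{for all }\xi\in\R^d\setminus\{0\}.
\end{equation}
Let $\mathbf1:=(1,\dots,1)$. For $z\in\C^m$ put
\[I(u;z):=\e\Bigl(-\frac{uAu}{2\tau}-\sum_{j\le d}\frac{z_ju_j}\tau\Bigr)\frac{\prod_{j\le d}\varphi(u_j)}{\prod_{j>d}\varphi(\ell_j(u)+z_j-1)},\]
and
\[Z(z):=\int_{-\frac\tau2\mathbf1+\lambda\R^d}I(u;z)\,du.\]
We call $(\lambda,z)$ \emph{admissible} if $\lambda$ is a direction and $\Im\bigl((z_j-\ell_j(\mathbf 1)\tau/2)/\lambda\bigr)>0$ for all $j>d$. The contour then avoids the poles, and the integrand has Gaussian decay by \eqref{phi_bound} and \eqref{Positive}. The integral is holomorphic in $\lambda$, continuous up to $\Im\lambda=0$, and unchanged when $\lambda$ is multiplied by a positive number. Hence it does not depend on $\lambda$, and it is holomorphic in $(z,\tau)$. For a similar reason, the contour may be translated as long as it meets no pole.

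\begin{lemma}\label{Lemma_Bilinear}
There is a matrix $\Gamma(k,k')$ indexed by $\Z^m$, with finitely many non-zero entries, all in $\Z[q^{\pm1/2},x]$, that has the following property. Let $\tau\in\HH$ with $\Re\tau>0$, and put
\[\tilde x_j:=\e(-z_j/\tau),\qquad x_j:=\e(-z_j)\ \ (j\le d),\qquad x_j:=q^{-1}\e(-z_j)\ \ (j>d).\]
If $(\lambda,z-k\tau)$ is admissible for every $k$ that occurs, then, as meromorphic functions of $z$,
\begin{equation}\label{Bilinear}
\varphi(-\tau)^d\,\Phi(\tilde x;\tq)=(-1)^m\sum_{k,k'}Z(z-k\tau)\,\Gamma(k,k')f(k').
\end{equation}
\end{lemma}

\begin{proof}
By analytic continuation, we may assume that each $z_j$ with $j>d$ is near a large positive multiple of $\tau$ and is not in $\Z+\Z\tau$. We may then take $\lambda=1$.

The first formula in \eqref{phi_eq} gives
\[Z(z)-Z(z+\tau e_j)=x_jq^{-\hat A_{jj}/2}Z(z+\tau\hat Ae_j).\]
For $j>d$ this holds for the integrands. For $j\le d$ it follows from the substitution $u\mapsto u+\tau e_j$. So the row vector $Z_k:=Z(z-k\tau)$ satisfies $Z\cD_j=0$ at all the points needed below, where the $k_j$ with $j>d$ stay bounded.

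Let $\theta_1,\dots,\theta_m$ be anticommuting variables and put $\cD:=\sum_j\theta_j\cD_j$, so that $\cD^2=0$. For $\nu\in\Z^m$ let $\chi_i$ be multiplication by the indicator function of $k_i>\nu_i$, and put $\Omega_i:=\cD\chi_i-\chi_i\cD$. Then $\Omega_i$ anticommutes with $\cD$, and it is a band matrix supported near the hyperplane $k_i=\nu_i$. Therefore
\[\Omega_1\cdots\Omega_m=\Gamma_\nu\,\theta_1\cdots\theta_m,\]
where $\Gamma_\nu$ is supported within a bounded distance of $(\nu,\nu)$. We take $\Gamma:=\Gamma_0$.

Changing $\nu_i$ by one changes $\chi_i$ by the indicator function $\delta$ of a hyperplane. The product then changes by $\pm\cD X\pm X\cD$, where $X=\Omega_1\cdots\Omega_{i-1}\delta\,\Omega_{i+1}\cdots\Omega_m$ has finite support. As $Z\cD=0$ and $\cD f=0$, the number $Z\Gamma_\nu f$ does not depend on $\nu$. It is an analogue, in several variables, of Lagrange's bilinear concomitant.

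We evaluate it at $\nu=(n,\dots,n,0,\dots,0)$, with $d$ entries $n$, and let $n\to\infty$. For $k$ near $\nu$ we have $f(k)\to\prod_{j>d}1/(x_jq^{k_j})_\infty$. The integrand of $Z_k$ contains the factors $\e(k_ju_j)$, $j\le d$. We move each $u_j$ from $\Im u_j=-\frac12\Im\tau$ to $\Im u_j=\frac12\Im\tau$. This crosses the poles $u_j=n_j\in\N$, at which
\[2\pi i\Res_{u=n_j}\varphi(u)=\frac{(\tq;\tq)_\infty}{(q)_\infty(\tq;\tq)_{n_j}}=\frac{\varphi(-\tau)}{(\tq;\tq)_{n_j}}.\]
By \eqref{phi_bound} and \eqref{Positive}, every term that still contains an integral is $O(|q|^{n/2})$. Hence
\[Z_k\to\varphi(-\tau)^d\,\Phi(\tilde x;\tq)\prod_{j>d}(x_jq^{k_j+1})_\infty .\]

In the limit, $\cD_j=1-S^{e_j}$ for $j\le d$. A coordinate $i>d$ is then shifted by $\cD_i$ only. Among the remaining operators $\cD_1,\dots,\cD_d$, a coordinate $i\leq d$ is also shifted by $\cD_i$ only. So $\Gamma_\nu$ reduces to $\prod_i(\cD_i\chi_i-\chi_i\cD_i)$. The only non-zero entry of this matrix is $(-1)^m$, at $(\nu,\nu+\mathbf1)$. The infinite products cancel, and \eqref{Bilinear} follows.
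\end{proof}

\section{Proof of Theorem~\ref{THM_Rank}}\label{Sec_Rank}

Series of finite rank form a $\Z[q^{\pm1}]$-module, so it is enough to treat one series from Lemma~\ref{Lemma_Normal}. Such a series need not satisfy \eqref{Positive}. We force this condition with extra factors, and then remove them by a Laplace transform.

Denote the given number of parameters by $m_0$. Since $\xi A\xi>0$ when $\xi\ne0$ and $\xi_-=0$, compactness gives $K\in\N$ and $\delta>0$ with
\begin{equation}\label{K_choice}
\xi A\xi+(K/2-1)|\xi_-|^2\geq\delta|\xi|^2\qquad(\xi\in\R^d).
\end{equation}
We adjoin $K$ copies of each coordinate to the forms $\ell_j$. Then $m=m_0+Kd$, and \eqref{Positive} holds. Write $\zeta_j=\e(-\alpha_j)$ with $\alpha_j\in\Q$, fix real numbers $\gamma_j$ that are linearly independent over $\Q$, and put
\[z_j:=\beta_j+\alpha_j\tau+\gamma_j\eta\quad(j\le m_0),\qquad z_j:=T+\alpha_j\tau\quad(j>m_0).\]
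Here $\eta$ is a small complex variable, and $\alpha_j\in\Z$ for $j>m_0$. Adding integers to the $\alpha_j$ does not change $\tilde x$. We take them large enough, in terms of $\hat A$ only, for all the pairs below to be admissible. At $\eta=0$, the function $\Phi(\tilde x;\tq)$ tends to $F(\tq)$ as $\e(-T/\tau)\to0$. Put $t:=\e(-T)$, and let $k$ run over the finitely many indices in \eqref{Bilinear}.

\smallskip\noindent\emph{A recurrence in $T$.} We use Sister Celine's counting argument, as in \cite{WZ}. Consider the $(N+1)^{d+1}$ shifts $(u,T)\mapsto(u-n\tau,T+i\tau)$ of $I(u;z-k\tau)$, with $0\le n_j,i\le N$, and multiply each of them by $x_1^{n_1}\cdots x_d^{n_d}$. By \eqref{phi_eq}, they all equal one common function times Laurent polynomials of degree $O(N)$ in $\e(u_1),\dots,\e(u_d)$. The coefficients lie in $\Q(q^{1/2},t,x_{d+1},\dots,x_{m_0})$. There are only $O(N^d)$ monomials, so the shifts are linearly dependent over this field for some $N$ that depends only on $\hat A$. Integrating the relation gives
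\begin{equation}\label{T_rec}
\sum_{i=0}^NP_i\,Z_k(T+i\tau)=0,
\end{equation}
with polynomials $P_i$ in $q^{1/2},t,x_1,\dots,x_{m_0}$. They are not all zero, because different $n$ carry different monomials in $x_1,\dots,x_d$. They also do not all vanish as functions of $(\tau,t,\eta)$, by the choice of the $\gamma_j$.

\smallskip\noindent\emph{Growth in $T$.} Let $\tau$ lie in a small disc $U$ around a positive integer $\tau_0$, and put $\mu:=-i\sqrt{\tau/\tau_0}$. We assume that $|\mu+i|<1/4$ on $U$. Let $T$ lie in the half-strip $T=\mu R+v\tau$, where $0\le v\le N$ and $R\geq R_0$, with $R_0$ large. We claim that
\begin{equation}\label{Growth}
|Z_k(T)|\leq C'e^{CR},\qquad\text{where $C$ does not depend on $\tau_0$.}
\end{equation}
Take $\lambda:=\mu e^{i\tau_0/R}$. This is a direction with $\pi/R\le\kappa\le2\pi/R$. Moreover, $T-\lambda R$ is close to $(v-1)\tau$, so $(\lambda,z-k\tau)$ is admissible. We apply \eqref{phi_bound} to each factor of $I$, with $\xi_j+R$ in place of $\xi$ in the new factors. The base points are $O(|\tau|)$, and so are the $z_j$ with $j\le d$. So all the linear rates are bounded independently of $\tau_0$, and
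\[|I|\le C'\exp\Bigl(-\kappa\Bigl(\xi A\xi-|\xi_-|^2+K\sum_{j\le d}(\xi_j+R)_-^2\Bigr)+C(|\xi|+R)\Bigr).\]
We have $(\xi_j+R)_-^2\geq\frac12(\xi_j)_-^2-R^2$. By \eqref{K_choice}, the exponent is at most $-\pi\delta|\xi|^2/R+2\pi KdR+C(|\xi|+R)$. Integration over $\xi$ proves \eqref{Growth}.

\smallskip\noindent\emph{Removing $\eta$.} For small $t$, the function $f(k')$ has a pole of order at most $m_0$ at $\eta=0$. Indeed, the only denominators that can vanish there are $1-\e(-\gamma_j\eta)$, and these do not depend on $\tau$. We take the constant term in $\eta$ of \eqref{Bilinear}, and expand the factors $\Gamma f$ in powers of $t$. For fixed $\tau\in U\cap\HH$ and $T=\mu R$, $R\to\infty$, this gives
\begin{equation}\label{Approx}
\varphi(-\tau)^dF(\tq)=\sum_{W}\sum_{a=0}^Jg_{W,a}(\tau)\,t^aW(T)+O(e^{-cR}),\qquad c>0.
\end{equation}
Here $W$ runs over the first $m_0+1$ Taylor coefficients in $\eta$ of the $Z_k$. They satisfy \eqref{Growth} by Cauchy's estimate. As $|t|\le e^{-\pi R}$, the cut-off $J$ can be chosen independently of $\tau_0$. The functions $g_{W,a}$ are holomorphic on $\HH$ and do not depend on $\tau_0$. They involve $\tau$ only through $q^{1/2}$ and the $q^{\alpha_j}$, so they have a common integer period.

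\smallskip\noindent\emph{Removing $T$.} For $|\Im y|<1$ and large $\Re y$ put
\[\widehat W(y):=\int_{\mu R_0}^{\mu\infty}W(T)\,\e(-yT)\,dT.\]
This is holomorphic in $y$ and in $\tau\in U$. We continue it by Bernstein's method \cite{Bernstein}. By Cauchy's theorem, the transform of $t^aW(T+i\tau)$, $0\le i\le N$, is $\e(\tau(y+a))^i\,\widehat W(y+a)$ plus an entire function of $y$.

Divide \eqref{T_rec} by a power of $\eta$, so that its coefficients do not all vanish at $\eta=0$. Let $t^a$ be the lowest power of $t$ that occurs at $\eta=0$. Comparing coefficients in $\eta$ and transforming, we express $b(\e(\tau(y+a)))\widehat W(y+a)$ in terms of entire functions, the $\widehat W(y+a')$ with $a'>a$, and the transforms of earlier Taylor coefficients. Here $b$ is a non-zero polynomial whose coefficients are holomorphic in $\tau$. By induction, every $\widehat W$ extends meromorphically to $\{|\Im y|<1\}\times U$.

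Now apply the transform to \eqref{Approx}. The error term gives a function that is holomorphic near $[0,\infty)$, and the constant $1$ gives $\e(-y\mu R_0)/(2\pi iy)$. Comparing residues at $y=0$, we obtain
\[\varphi(-\tau)^dF(\tq)=2\pi i\sum_W\sum_{a=0}^Jg_{W,a}(\tau)\Res_{y=a}\widehat W(y)\]
for $\tau\in U\cap\HH$ outside a discrete set. Outside a discrete set, the residues are given by meromorphic functions on all of $U$. The function $\varphi(-\tau)^{-1}$ is also meromorphic on $U$. This is \eqref{Finite_rank}, and Theorem~\ref{THM_Rank} is proved.\qed

\section{Linear forms inside the unit disc}\label{Sec_Size}

In this section and the next we consider sequences that depend on a parameter $D\to\infty$, and we pass to subsequences freely. A sequence of Laurent polynomials is \emph{moderate} if its exponents are $O(D)$ and its coefficients are integers of size $e^{o(D)}$. A \emph{moderate form} is a sequence $G=\sum_jP_jF_j$ with fixed $F_j\in\cR$ and moderate $P_j$.

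\begin{lemma}\label{Lemma_Size}
Let $G$ be a moderate form with $\ord G\geq n$, where $n=O(D)$. Then
\[\log|G(q)|\le n\log|q|+o(D)\qquad(0<|q|<1).\]
If $\ord G=n$, then along a subsequence equality holds for almost all $q$.
\end{lemma}

\begin{proof}
The function $u:=D^{-1}\log|q^{-n}G|$ is subharmonic in the unit disc. It is at most $C\log(1/\rho)+o(1)$ on $|q|=\rho$, and hence on $|q|\le\rho$. Letting $\rho\to1$, we get $\limsup u\le0$ locally uniformly. If $\ord G=n$, then $u(0)\geq0$, because the leading coefficient is an integer. The mean value inequality now forces $u\to0$ in $L^1_{\rm loc}$.
\end{proof}

Given finitely many elements of $\cR$, we choose a common list $g_1,\dots,g_r$ and a common period $p$ in \eqref{Finite_rank}. For distinct positive multiples $\tau_i$ of $p$ and for $w$ near $0$, we put
\[X_i(w):=\e\Bigl(\frac{-1}{w+\tau_i}\Bigr),\qquad\omega_i(w):=\frac{2\pi}{|w+\tau_i|^2}.\]
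Then $\log|X_i|=-\omega_i\Im w$. Each of the given series satisfies
\begin{equation}\label{Translates}
F(X_i(w))=\sum_{j=1}^rZ_{ij}(w)g_j(w)\qquad(\Im w>0),
\end{equation}
with $Z_{ij}$ meromorphic at $w=0$. The point is that the $g_j$ do not depend on $i$. Since $F(1/X_i(w))=\overline{F(X_i(\bar w))}$, a formula of the same kind holds for $F(1/X_i(w))$ when $\Im w<0$.

We first prove a bound of Liouville's type.

\begin{lemma}\label{Lemma_Liouville}
A non-zero moderate form $G$ has $\ord G=O(D)$.
\end{lemma}

\begin{proof}
Suppose that $N:=\ord G$ satisfies $N/D\to\infty$. Lemma~\ref{Lemma_Size}, with $N$ in place of $D$, gives
\[\log|G(X_i)|=-N\omega_i\Im w+o(N)\qquad(0\le i\le r)\]
for almost all small $w\in\HH$. By \eqref{Translates}, we have $G(X_i)=\sum_jB_{ij}g_j$ with an $(r+1)\times r$ matrix $B$. After moving a power of $w$ into the $g_j$, the entries of $B$ are holomorphic and of size $e^{o(N)}$ on a fixed disc around $0$.

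Let $m$ be a minor of $B$. We apply the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hormander} and the maximum principle to $N^{-1}\log|m|$. Along a subsequence, either this function tends to $0$ almost everywhere, or it is at most $-\delta<0$ on the disc of half the radius. We call $m$ \emph{large} or \emph{small} accordingly.

Take a large minor of maximal size, possibly the empty one, and adjoin one more row. The cofactors $c_i$ obtained from these rows are not all small. On the other hand, each $\sum_ic_iB_{ij}$ is zero or a small minor. So $\sum_ic_iG(X_i)=O(e^{-\delta N})$ for each fixed small $w\in\HH$. The $\omega_i$ are distinct. Hence, for almost all $w$, one of the terms with large $c_i$ dominates the others, and it has size $e^{-N\omega_i\Im w+o(N)}$. This is a contradiction when $\Im w$ is small.
\end{proof}

\section{The auxiliary form}\label{Sec_Aux}

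Let $s\geq2$, and let $L=(L_j)$ and $M=(M_j)$ be as in Theorem~\ref{THM_Subspace}. For $a,b\in\Z^s$ put
\[\cS(a,b):=\{x\in\Q[q^{\pm1}]^s:\ \ord L_j(x)\geq a_j\text{ and }\deg M_j(x)\le b_j\text{ for all }j\}.\]
The next theorem corresponds to Schmidt's theorem on the next to last minimum \cite[Chapter VI]{Schmidt}. Roth and Schmidt evaluate an auxiliary polynomial at many different approximations. We evaluate ours at one approximation and at many points $X_i(w)$.

\begin{theorem}\label{THM_Hyper}
Let $\varepsilon>0$. There is no sequence of distinct hyperplanes $H\subset\Q(q)^s$, with $D\to\infty$, such that each $H$ is spanned by vectors from some $\cS(a,b)$ with
\begin{equation}\label{Weights}
|a_j|,|b_j|\le D\qquad\text{and}\qquad\sum_ja_j-\sum_jb_j\geq\varepsilon D.
\end{equation}
\end{theorem}

\begin{proof}
Suppose that there is such a sequence. We may assume that $\varepsilon\le1$.

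\smallskip\noindent\emph{Step 1: a basis of small height.} Put $n:=\lfloor\varepsilon D/(2s)\rfloor$ and $\cS':=\cS(a,b+n\mathbf1)$. For large $D$, the determinant of $s$ vectors of $\cS'$ vanishes, since otherwise its order would exceed its degree. So $\cS'\subset H$. A proper subspace $H'$ of $H$ misses some $x\in\cS(a,b)$. The vectors $x,qx,\dots,q^nx$ then show that $H'\cap\cS'$ has codimension greater than $n$ in the $\Q$-space $\cS'$.

The space $\cS'$ is defined by $O(D)$ linear equations in $O(D)$ unknowns. Their coefficients are integers of size $e^{o(D)}$, because our series converge in the punctured unit disc. By Siegel's lemma in the form of \cite{BV}, the kernel of an integer matrix $B$ with independent rows has a $\Q$-basis of integer vectors whose maximum norms have product at most $(\det BB^T)^{1/2}$. In our case this is $e^{o(D^2)}$. We discard the $n$ longest basis vectors. The others have size $e^{o(D)}$, and they still span $H$ over $\Q(q)$.

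After changing $b$, $D$ and $\varepsilon$, we may therefore assume that $H$ has a basis $x_1,\dots,x_{s-1}\in\cS(a,b)$ with moderate entries.

\smallskip\noindent\emph{Step 2: the equation of $H$.} Let $Y_j$ be the signed minor of the matrix $(L_i(x_l))$ that omits row $j$, and define $Y_j^*$ in the same way from $M$. If $y$ is the vector of signed maximal minors of $(x_1,\dots,x_{s-1})$, then
\begin{equation}\label{Equation_H}
y\cdot x=\frac1{\det L}\sum_jY_jL_j(x)=\frac1{\det M}\sum_jY^*_jM_j(x).
\end{equation}
We may assume that the sets $I:=\{i:Y_i\ne0\}$ and $J:=\{j:Y^*_j\neq0\}$ do not vary along the sequence. By Lemma~\ref{Lemma_Liouville}, we may also assume that $\ord Y_i/D$ and $\deg Y_j^*/D$ converge for $i\in I$ and $j\in J$.

Suppose that the limits of $\ord Y_i/D$ are all equal, and that the limits of $\deg Y^*_j/D$ are all equal. Then $\ord Y_i=\ord y+o(D)$ and $\deg Y_j^*=\deg y+o(D)$, where $\ord y$ is the least order of an entry of $y$. As $\ord y\le\deg y$, we get
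\[\sum_la_l-a_i\le\ord Y_i\le\deg Y_j^*+o(D)\le\sum_lb_l-b_j+o(D).\]
So $a_i-b_j\geq\varepsilon D-o(D)$ for all $i\in I$ and $j\in J$. Let $y^0$ be the vector attached to the first hyperplane of the sequence, and let $x\in\cS(a,b)$. By \eqref{Equation_H} for $y^0$, the Laurent polynomial $y^0\cdot x$ has order at least $\min_Ia_i-O(1)$ and degree at most $\max_Jb_j+O(1)$. It therefore vanishes for large $D$. This is impossible, because the hyperplanes are distinct.

The hypotheses are symmetric under $q\mapsto1/q$. After renumbering, we may thus assume that $Y_1Y_2\neq0$ and
\begin{equation}\label{Spread}
\ord(Y_2/Y_1)=\vartheta D+o(D),\qquad\vartheta>0.
\end{equation}

\smallskip\noindent\emph{Step 3: construction of the form.} Choose $r$ and $p$ in \eqref{Translates} for the entries of the adjugate matrices of $L(q)$ and $M(1/q)$. Put $\eta:=\varepsilon/(4s(s+1))$. Call a word $\mathbf j\in\{1,\dots,s\}^k$ \emph{balanced} if every letter has frequency within $\eta$ of $1/s$. By Hoeffding's inequality, at most $2se^{-2\eta^2k}s^k$ words are not balanced. We fix $k$ so large that
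\begin{equation}\label{k_choice}
4se^{-2\eta^2k}(k+1)^r<1.
\end{equation}
Let $\tau_1,\dots,\tau_k$ be consecutive multiples of $p$. We take them so large that $|\omega_i(w)/\omega-1|\le\eta$ for $|w|\le1$, where $\omega:=\omega_1(0)$.

Let $\cA$ be a $k$-linear form on $\C^s$ whose $s^k$ coefficients are meromorphic germs at $w=0$. Let $u_1,\dots,u_s$ be the columns of $L^{-1}$, and put
\[\cA_{\mathbf j}(w):=\cA\bigl(u_{j_1}(X_1),\dots,u_{j_k}(X_k)\bigr)\qquad(\Im w>0).\]
For $\Im w<0$, define $\cA^*_{\mathbf j}$ in the same way from $M^{-1}$.

By \eqref{Translates}, $\cA_{\mathbf j}\prod_i\det L(X_i)$ is a polynomial of degree $k$ in $g_1,\dots,g_r$. Its coefficients are linear forms, over the field of germs, in the coefficients of $\cA$. So $\cA_{\mathbf j}=0$ follows from at most $(k+1)^r$ linear equations over this field. The same is true of $\cA_{\mathbf j}^*=0$. By \eqref{k_choice}, there is a form $\cA\neq0$ such that
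\[\cA_{\mathbf j}=0\quad\text{and}\quad\cA^*_{\mathbf j}=0\qquad\text{whenever $\mathbf j$ is not balanced.}\]
We scale $\cA$ so that it is holomorphic on a small closed disc $|w|\le\rho$. The form $\cA$ does not depend on $D$.

\smallskip\noindent\emph{Step 4: the form is small on $H$.} For $1\le l_1,\dots,l_k\le s-1$ put
\[E(w):=\cA\bigl(x_{l_1}(X_1),\dots,x_{l_k}(X_k)\bigr).\]
This function is holomorphic on the whole disc, and $\log|E|\le CD$ there. For $\Im w>0$,
\[E=\sum_{\mathbf j\text{ balanced}}\cA_{\mathbf j}\prod_{i=1}^kL_{j_i}(x_{l_i})(X_i).\]
Let $\bar a$ and $\bar b$ be the means of the $a_j$ and of the $b_j$. For a balanced word, $\sum_i\omega_ia_{j_i}$ differs from $k\omega\bar a$ by at most $k\omega(s+1)\eta D=k\omega\varepsilon D/(4s)$. We apply Lemma~\ref{Lemma_Size}, and argue in the same way with $M$ in the lower half-plane. For all but countably many $w$ on the upper semicircle $|w|=\rho$, this gives
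\begin{align*}
\log|E(w)|&\le-k\omega\Bigl(\bar a-\frac{\varepsilon D}{4s}\Bigr)\Im w+o(D),\\
\log|E(\bar w)|&\le\phantom{-}k\omega\Bigl(\bar b+\frac{\varepsilon D}{4s}\Bigr)\Im w+o(D).
\end{align*}
By \eqref{Weights}, the sum of the right-hand sides is at most $-k\omega\varepsilon D\Im w/(2s)+o(D)$. Fatou's lemma shows that, for some $\delta>0$ and all large $D$, the mean of $\log|E|$ over the circle is at most $-2\delta D$. We apply Poisson's inequality to the non-positive subharmonic function $\log|E|-CD$. It gives a radius $\rho'>0$, independent of $D$, such that
\begin{equation}\label{E_small}
|E(w)|\le e^{-\delta D}\qquad(|w|\le\rho').
\end{equation}

\smallskip\noindent\emph{Step 5: the form is not that small.} Almost every $w\in\HH$ with $|w|\le\rho'$ has the following properties.
\begin{itemize}
\item The matrices $L(X_i)$ are invertible, and $\cA_{\mathbf j}(w)\neq0$ unless $\cA_{\mathbf j}$ vanishes identically.
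\item Equality holds in Lemma~\ref{Lemma_Size} for $Y_1$ and $Y_2$ at every $X_i(w)$.
\item The $2^k$ subset sums of the $\omega_i(w)$ are distinct. This is because the $\omega_i$ are linearly independent real analytic functions.
\end{itemize}
Fix such a point. The constants $C$ below depend neither on $w$ nor on $D$.

For $j\geq2$ put $v_j:=u_j-(Y_j/Y_1)u_1$. By \eqref{Equation_H}, these vectors are linear combinations of $x_1,\dots,x_{s-1}$. The coefficients form the inverse of the matrix $(L_j(x_l))_{j\geq2}$, whose determinant is $\pm Y_1$. So at $q=X_i$ they are at most $e^{CD\Im w+o(D)}$. By \eqref{E_small}, every word $\mathbf j$ without the letter $1$ satisfies
\begin{equation}\label{Upper}
\bigl|\cA\bigl(v_{j_1}(X_1),\dots,v_{j_k}(X_k)\bigr)\bigr|\le e^{-\delta D+CD\Im w+o(D)}.
\end{equation}

Among the words with $\cA_{\mathbf j}\neq0$, take one with the fewest letters greater than $2$. Replace each of its letters $1$ by $2$, and call the result $\mathbf j$. For a set $V$ of positions, let $\mathbf j^V$ be the word $\mathbf j$ with the letters in $V$ replaced by $1$. By minimality, $\cA_{\mathbf j^V}=0$ unless $j_i=2$ for all $i\in V$. Hence
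\[\cA\bigl(v_{j_1}(X_1),\dots,v_{j_k}(X_k)\bigr)=\sum_{V\subset\{i\,:\,j_i=2\}}\cA_{\mathbf j^V}(w)\prod_{i\in V}\Bigl(-\frac{Y_2(X_i)}{Y_1(X_i)}\Bigr).\]
At least one term is non-zero. By \eqref{Spread}, a non-zero term has size
\[\exp\Bigl(-\vartheta D\Im w\sum_{i\in V}\omega_i(w)+o(D)\Bigr).\]
These rates are distinct, so one term dominates, and the sum has size at least $e^{-CD\Im w+o(D)}$. This contradicts \eqref{Upper} when $\Im w$ is small.
\end{proof}

\section{Proof of the main theorems and their implications}\label{Sec_Proof}

The passage from Theorem~\ref{THM_Hyper} to Theorem~\ref{THM_Subspace} follows Schmidt's use of Davenport's lemma and exterior powers \cite{Schmidt}. The place of Minkowski's theorem is taken by the splitting of vector bundles on the projective line \cite{HM}. For $a,b\in\Z^s$, it provides a basis $x_1,\dots,x_s$ of $\Q[q^{\pm1}]^s$ and integers $\mu_1\geq\dots\geq\mu_s$ such that
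\[U:=\bigl(q^{-a_i}L_i(x_j)\bigr)\in GL_s(\Q[[q]]),\qquad\bigl(q^{\mu_j-b_i}M_i(x_j)\bigr)\in GL_s(\Q[[1/q]]).\]
The vectors $q^nx_j$ with $0\le n\le\mu_j$ then form a basis of $\cS(a,b)$. Taking determinants gives
\begin{equation}\label{Sum_mu}
\sum_j\mu_j=\sum_jb_j-\sum_ja_j+O(1).
\end{equation}
Suppose that $D\geq1$ and $|a_j|,|b_j|\le D$. Then $\ord x_1\le\deg x_1$ gives $\mu_1\le2D+O(1)$, so all the $\mu_j$ are $O(D)$. Let $W_m$ be the $\Q(q)$-span of $x_1,\dots,x_m$. If $\mu_m>\mu_{m+1}$, then $W_m$ is spanned by $\cS(a,b-\mu_m\mathbf1)$, so it is determined by $a$, $b$ and $m$.

\begin{lemma}\label{Lemma_Gap}
Let $\varepsilon>0$. Only finitely many spaces $W_m$ arise from data with $D\geq1$, $|a_j|,|b_j|\le D$ and $\mu_m-\mu_{m+1}\geq\varepsilon D$.
\end{lemma}

\begin{proof}
Along a sequence of distinct spaces we have $D\to\infty$, and we may assume that $m$ is fixed.

First let $m=s-1$. We renumber the pairs $(L_i,a_i)$ so that the leading principal minors of $U(0)$ are non-zero. Put $\rho_j:=\mu_j-\mu_{s-1}$ for $j<s$, and $\rho_s:=0$. For $j<s$ we look for a vector
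\[y_j=q^{\rho_j}\Bigl(x_j+\sum_{i<j}p_ix_i\Bigr),\qquad p_i\in\Q[q],\quad\deg p_i<\rho_i-\rho_j,\]
with $\ord L_i(y_j)\geq a_i+\rho_i$ for all $i$. For $i\geq j$ this is automatic. For $i<j$ it is a square linear system in the coefficients of the $p_i$. The homogeneous system has no non-zero solution, because the coefficient vector of the lowest power of $q$ in a solution would be annihilated by a leading principal submatrix of $U(0)$. So $y_j$ exists.

The vectors $y_1,\dots,y_{s-1}$ span $W_{s-1}$, and they lie in $\cS(a',b')$ with $a':=a+\rho$ and $b':=b-\mu_{s-1}\mathbf1$. These weights are $O(D)$. By \eqref{Sum_mu}, $\sum a_j'-\sum b_j'=\mu_{s-1}-\mu_s+O(1)$. This contradicts Theorem~\ref{THM_Hyper}.

For general $m$ we pass to the $(s-m)$-th exterior powers of $L$ and $M$. They satisfy the same hypotheses, since $\cR$ is a ring. The new weights are sums of $s-m$ old weights, the new basis consists of the exterior products of the $x_j$, and the new exponents are the corresponding sums of the $\mu_j$. The two smallest exponents differ by $\mu_m-\mu_{m+1}$. The associated hyperplane is the kernel of exterior multiplication by $x_1\wedge\dots\wedge x_m$, so it determines $W_m$. The first case now applies.
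\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM_Subspace}]
The case $s=1$ is clear. Let $s\geq2$ and $\varepsilon\le1$. The vectors at which some $L_j$ or $M_j$ vanishes lie in finitely many proper subspaces. Let $x$ be any other vector that violates \eqref{Subspace_ineq}, where $C$ is a large integer, and put $D:=\deg x+C$. Then $\ord L_j(x)\geq-D$ and $\deg M_j(x)\le D$. Put
\[a_j:=\min\bigl(\ord L_j(x),\,2sD\bigr),\qquad b_j:=\max\bigl(\deg M_j(x),\,-2sD\bigr).\]
We have $x\in\cS(a,b)$ and $\sum a_j-\sum b_j\geq\varepsilon D$. So $x$ lies in the span of the $x_j$ with $\mu_j\geq0$, while $\mu_s\le-\varepsilon D/(2s)$ by \eqref{Sum_mu}. Hence $x\in W_m$ for some $m<s$ with $\mu_m-\mu_{m+1}\geq\varepsilon D/(2s^2)$. Lemma~\ref{Lemma_Gap} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM_Main}]
By expanding the coefficients of the $P_j$ in a basis over $\Q$, we may assume that $P=(P_j)\in\Q[q]^s$. Put $L(P):=\sum_jP_jF_j$. We prove the bound for the polynomial vectors in a subspace $V\subset\Q(q)^s$, by induction on $n:=\dim V$.

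There is nothing to prove if $L$ vanishes on $V$. Otherwise, choose $n$ of the coordinates that identify $V$ with $\Q(q)^n$. After multiplication by a fixed polynomial, $L$ becomes a non-zero form in these coordinates with coefficients in $\cR$. We apply Theorem~\ref{THM_Subspace}. For the $L_j$ we take this form and $n-1$ of the coordinates, and for the $M_j$ we take all $n$ coordinates. Polynomials have non-negative order, so the bound holds outside finitely many proper subspaces of $V$. These are covered by the induction.
\end{proof}

The case $s=2$ is the analogue of Roth's theorem.

\begin{corollary}\label{Cor_Roth}
Let $F\notin\Q(q)$ be a quotient of two elements of $\cR$, and let $\varepsilon>0$. There is a constant $C$ such that all non-zero $P,Q\in\C[q]$ satisfy
\[\ord(F-P/Q)\le(1+\varepsilon)(\deg P+\deg Q)+C.\]
\end{corollary}

In terms of coefficients, this rules out accidental recurrences of every length.

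\begin{corollary}\label{Cor_Rec}
Let $F=\sum_{n\geq0}a(n)q^n\in\cR$ be irrational, and let $\varepsilon>0$. There is a constant $C$ with the following property. If $N\geq0$, the complex numbers $c_0,\dots,c_v$ are not all zero, and
\[c_0a(n)+c_1a(n-1)+\dots+c_va(n-v)=0\qquad(N<n\le N+H),\]
then $H\le v+\varepsilon(N+v)+C$.
\end{corollary}

\begin{proof}
The series $F\sum_ic_iq^i$ is a polynomial of degree at most $N$ plus $O(q^{N+H+1})$. Apply Theorem~\ref{THM_Main} to $F$ and $1$.
\end{proof}

Here $H=v$ can always be reached. The corollary applies, for example, to the partition function, to the number of Capparelli partitions in \eqref{Cap}, and to the coefficients of Ramanujan's mock theta functions.

Since $\cR$ is a ring, Theorem~\ref{THM_Main} also covers algebraic relations. For instance, a non-zero series $P(q,E_2,E_4,E_6)$, of degree at most $D$ in $q$ and of total degree at most $t$ in the Eisenstein series, has order at most $(1+\varepsilon)\binom{t+3}3D+C(t,\varepsilon)$. For fixed $t$, this gives the best possible constant in the estimate $O(Dt^3)$ of \cite{Nesterenko}. That estimate, unlike ours, is uniform in $t$.

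Finally, a polynomial and its dual can be used at the same time, as in \cite{BU}. The count of unknowns remains correct.

\begin{corollary}\label{Cor_Dual}
Let $F_1,\dots,F_s,G_1,\dots,G_s\in\cR$ and $\varepsilon>0$. There is a constant $C$ such that
\[\ord\sum_jP_j(q)F_j(q)+\ord\sum_jq^DP_j(1/q)G_j(q)\le(s+\varepsilon)D+C\]
whenever the $P_j\in\Q[q]$ have degree at most $D$ and neither sum is zero.
\end{corollary}

\begin{proof}
We repeat the proof of Theorem~\ref{THM_Main}. For the $M_j$ we now take $M(P):=\sum_jP_j(q)G_j(1/q)$ and $n-1$ of the coordinates. This gives $\ord L(P)\le\deg M(P)+(n-1+\varepsilon)D+C$. The second sum in the statement has order $D-\deg M(P)$.
\end{proof}

\section{Outlook}\label{Sec_Outlook}

Our proof argues by contradiction and does not compute the constant $C$. Theorem~\ref{THM_Main} therefore determines asymptotically how many coefficients must be checked, but it does not by itself certify an individual identity. Only one approximation enters the auxiliary form at a time, so the usual source of ineffectivity in Roth's method is absent. It would be valuable to have an explicit $C$.

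We do not know the true size of the error term. The example after Theorem~\ref{THM_Main} shows that it is at least $2\sqrt{D_1+\dots+D_s}$ in general.

Sections~\ref{Sec_Size}--\ref{Sec_Proof} use only three properties of a series: integer coefficients, convergence in the punctured unit disc, and finite rank. The Laurent series with these properties form a ring, and the theorems hold for all of them. The argument is archimedean, and it says nothing about the same questions modulo a prime.

\end{document}
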